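\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\Sol}{{\mathcal S}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Unique continuation from sets of positive measure]{Unique continuation from sets of positive measure for elliptic systems in the plane}
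\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an elliptic equation of any order, or a first order elliptic system, in a planar domain, with simple complex characteristics, Lipschitz leading coefficients and bounded lower order terms. Its solutions may have zeros of infinite order. We prove that, nevertheless, the zero set of a non-zero solution has measure zero, and locally has dimension less than $2$. We also prove H\"older propagation of smallness from measurable sets, and we show that the dimension of the zero set can be arbitrarily close to $2$. The positive results extend to a class of double characteristics and, in every dimension, to second order equations with nearly real complex coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Strong unique continuation fails for most elliptic operators. Alinhac \cite{Al} proved that if the symbol of a smooth operator $P$ in the plane has two simple, non-real and non-conjugate roots, then some equation $Pw=aw$, with $a$ smooth, has a non-zero solution with a zero of infinite order. This applies to a generic second order elliptic operator with complex coefficients, and to the operator of a generic anisotropic plate. On the other hand, it has been known since Carleman \cite{Car} that, when the characteristics are simple, a non-zero solution cannot vanish on an open set. The following question lies between these two results.

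\begin{problem}
Let $u$ be a non-zero solution of an elliptic equation or system in a planar domain, with simple complex characteristics, Lipschitz leading coefficients and bounded lower order coefficients. Can $u$ vanish on a set of positive measure?
\end{problem}

For second order equations with real leading coefficients the answer is negative in every dimension. A density point of the zero set is a zero of infinite order, and strong unique continuation applies; see de Figueiredo and Gossez \cite{FG} and Regbaoui \cite{Re}. For real equations in divergence form, Logunov and Malinnikova \cite{LM2} proved H\"older propagation of smallness from measurable sets, by using the almost monotonicity of the doubling index. Alinhac's examples rule out both arguments in the setting of the problem. The extensions of Carleman's theorem by Calder\'on \cite{Cal}, H\"ormander \cite{Ho}, Douglis \cite{Do}, and Hile and Protter \cite{HP} require vanishing Cauchy data or a zero of high exponential order. As far as we know, the problem has remained open even when the principal part has constant coefficients.

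The same obstacle appears in inverse problems. For plates whose symbol is a product of two quadratic factors, Morassi, Rosset, and Vessella proved a three sphere inequality \cite{MRV1}, and they estimated the area of an unknown inclusion under the assumption that it is ``fat'' \cite{MRV2}. Arbitrary measurable inclusions were treated in \cite{DLM} when the two factors coincide, in which case a doubling inequality holds.

Here we answer the question in the negative, and we allow some double characteristics as well. We call a locally Lipschitz function $A:\Omega\to\C^{m\times m}$ \emph{admissible} if $A(x)$ never has a real eigenvalue and if, near each point, there is an invertible Lipschitz matrix function $R$ such that
\begin{equation}\label{eqblock}
R^{-1}AR=\begin{pmatrix}A'&B\\0&A''\end{pmatrix},\qquad\text{with $A'(x)$ and $A''(x)$ normal.}
\end{equation}
The second block may be absent. In particular, $A$ is admissible if its eigenvalues are simple and non-real. We consider the solutions $u\in W^{1,2}_{loc}(\Omega;\C^m)$ of
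\begin{equation}\label{eqsys}
|\partial_2u+A\,\partial_1u|\leq M\,|u|\quad\text{a.e.\ in $\Omega$.}
\end{equation}
They are continuous, by elliptic regularity. We write $\HH^s_\infty$ for the $s$-dimensional Hausdorff content.

\begin{theorem}\label{teomain}
Let $n=2$, let $\Omega\subset\R^n$ be a domain, let $A$ be admissible, and let $F\subset\Omega$ be compact. There are $\ve,\delta,C>0$, depending only on $\Omega,A,M,F$, with the following property. If $u$ solves \eqref{eqsys}, $|u|\le1$ in $\Omega$, and $\sup_F|u|\geq e^{-N}$ with $N\geq1$, then
\begin{equation}\label{eqmain}
\HH^{n-\delta}_\infty\big(\{x\in F:|u(x)|\leq e^{-t}\}\big)\leq C\,(N/t)^{\ve}\quad\text{for all $t>0$.}
\end{equation}
In particular, a solution of \eqref{eqsys} which vanishes on a set of positive measure is identically zero.
\end{theorem}

If $E\subset F$ has positive measure, or just positive content, we may take $e^{-t}=\sup_E|u|$ in \eqref{eqmain}. After undoing the normalization, this gives
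$$\sup_F|u|\leq e\,\big(\sup_E|u|\big)^\theta\big(\sup_\Omega|u|\big)^{1-\theta},$$
where $\theta\in(0,1)$ is independent of $u$ and depends on $E$ only through its content. For scalar equations the result reads as follows.

\begin{coro}\label{coroscalar}
Let $P=\sum_{|\alpha|=d}a_\alpha\partial^\alpha$ be elliptic in a domain $\Omega\subset\R^2$. Suppose that, near each point, its symbol is a product of two homogeneous polynomials with complex Lipschitz coefficients, each without multiple roots (one of them may be constant). Let $0\le s<d$ and let $w\in W^{d,2}_{loc}(\Omega)$ satisfy
$$|Pw|\leq M\sum_{s\leq|\alpha|<d}|\partial^\alpha w|.$$
If $F\subset\Omega$ is compact, $|D^sw|\leq1$ in $\Omega$, and $\sup_F|D^sw|\geq e^{-N}$ with $N\ge1$, then
$$\big|\{x\in F:|D^sw(x)|\leq e^{-t}\}\big|\leq C\,(N/t)^\ve\quad\text{for all $t>0$,}$$
with $C,\ve>0$ depending only on $\Omega,P,M,F$.
\end{coro}

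This covers all strongly elliptic second order equations with complex Lipschitz coefficients. With $d=4$ and $s=2$, it covers the plate equation ${\rm div}\,{\rm div}(\mathbb P\,D^2w)=0$ when $\mathbb P\in C^{1,1}$ and the symbol factors as above. In that case, for every measurable $E\subset F$ with $|E|>0$,
$$\int_E|D^2w|^2\,dx\geq\frac{|E|}2\,\exp\big(-CN|E|^{-1/\ve}\big).$$
Upper estimates for the size of an inclusion rest on lower bounds for this integral, and no fatness of $E$ is needed here.

The exponents $\ve$ and $\delta$ must depend on the system, and the decay in \eqref{eqmain} cannot be faster than a power of $t$. This is shown by the next theorem, proved in Appendix \ref{appex}.

\begin{theorem}\label{teoex}
For each $\delta>0$ there are a constant diagonal matrix $A$ with distinct non-real eigenvalues, a disc $\Omega$, and a smooth solution $u$ of \eqref{eqsys} with $M=1$ whose zero set $Z$ is a Cantor set of Hausdorff dimension larger than $2-\delta$. Moreover, $\log(1/|u|)$ is comparable to $\dist(\cdot,Z)^{-\beta}$ for some $\beta>1/\delta$.
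\end{theorem}

In higher dimensions we need a smallness assumption. It does not restore strong unique continuation, since Alinhac's theorem applies to arbitrarily small complex perturbations of the Laplacian.

\begin{theorem}\label{teohigh}
For each $n\geq2$ there is $\kappa=\kappa(n)>0$ such that the following holds. Let $a^1,\dots,a^m$ be complex symmetric Lipschitz matrix functions in a domain $\Omega\subset\R^n$, with $|a^j-I|\leq\kappa$. Then the conclusions of Theorem \ref{teomain} hold for the solutions $u\in W^{2,2}_{loc}(\Omega;\C^m)$ of
\begin{equation}\label{eqhigh}
|\tr(a^jD^2u^j)|\leq M\,(|u|+|\nabla u|),\qquad j=1,\dots,m,
\end{equation}
with constants depending only on $\Omega,a^1,\dots,a^m,M,F$.
\end{theorem}

The proofs are built on an idea from Tolsa's work \cite{To} on boundary uniqueness for harmonic functions. In that work, too, no uniform bound for the frequency is available. Tolsa lets it grow along some chains of cubes, shows that it drops on a fixed proportion of the subcubes of each cube, and deduces from a law of large numbers that the drops prevail almost everywhere. His argument draws in turn on the combinatorial methods of Logunov and Malinnikova \cite{Lo}, \cite{LM1}. Related schemes were used for nodal sets in \cite{LMNN} and for dimension bounds in \cite{Ga}.

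In \cite{To} the possible growth at each step is small, because the boundary is almost flat. In Theorem \ref{teomain} there is no small parameter, and the doubling index may be multiplied by a large factor at each step. The new point is that large factors are rare. When the index $\tau$ tends to infinity and the scale tends to zero, the functions $\tau^{-1}\log(1/|u|)$ converge along a subsequence to a supersolution of a Pucci equation. The weak Harnack inequality of Krylov and Safonov then implies that a small power of the index decreases on average. This is the Key Lemma \ref{keylemma}. Limits of normalized logarithms are a classical tool for entire functions, where they are subharmonic; see \cite{Az}. Since we argue by compactness, we obtain no explicit value for $\delta$.

\section{The limit profiles}

We write $a\lesssim b$ if $a\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. The $L^2$ norm is denoted by $\|\cdot\|$, and matrices carry the operator norm. Cubes are closed, with sides parallel to the axes. A cube $Q$ has center $x_Q$ and side length $\ell(Q)$, and $5Q$ is its concentric dilate. We let $Q_0=[-\frac12,\frac12]^n$ and denote by $G$ the interior of $5Q_0$.

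We treat Theorems \ref{teomain} and \ref{teohigh} together. For $0<\eta\le1$, let $\Sol(\eta)$ be the class of continuous functions $u:5Q_0\to\C^m$ described below.
\begin{itemize}
\item \emph{Case I.} Here $n=2$, and $\Lambda\geq1$ and the sizes of the blocks are fixed. The function $u$ solves \eqref{eqsys} in $G$ with $M=\eta$, for some $A$ having the form of the right hand side of \eqref{eqblock}, with $|A|\leq\Lambda$, $\Lip(A)\leq\eta$, and $|\im\lambda|\geq1/\Lambda$ for all its eigenvalues $\lambda$.
\item \emph{Case II.} The function $u$ solves \eqref{eqhigh} in $G$ with $M=\eta$, for some $a^j$ with $|a^j-I|\leq\kappa$ and $\Lip(a^j)\leq\eta$. The constant $\kappa\le1/2$ will be chosen in Lemma \ref{lemII}.
\end{itemize}
If $u\in\Sol(\eta)$ and $Q\subset Q_0$ is a cube, then $u(x_Q+\ell(Q)\,\cdot)\in\Sol(\eta)$.

In both cases $u$ solves a uniformly elliptic linear system with Lipschitz leading coefficients and bounded lower order coefficients. So the interior $L^p$ estimates give
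\begin{equation}\label{eqint}
\sup_{B(x,\rho)}|u|+\|\nabla u\|_{L^p(B(x,\rho))}\leq C(\rho,p)\,\|u\|_{L^2(B(x,2\rho))}
\end{equation}
for $B(x,2\rho)\subset G$ and $2\le p<\infty$, uniformly in $u\in\Sol(1)$. In Case II the same bound holds for $\|D^2u\|_{L^p(B(x,\rho))}$.

For $\lambda\in\C\setminus\R$ we set
$$a_\lambda=\begin{pmatrix}|\lambda|^2&\re\lambda\\ \re\lambda&1\end{pmatrix},\quad\text{so that}\quad \tr(a_\lambda D^2\vphi)=(\partial_2+\lambda\partial_1)(\partial_2+\bar\lambda\partial_1)\vphi .$$
Its determinant is $(\im\lambda)^2$. Hence, for $\lambda$ as in Case I, the eigenvalues of $a_\lambda$ lie in $[\frac12\Lambda^{-4},2\Lambda^2]$. The corresponding Pucci operator is $\MM^-(X)=\inf_a\tr(aX)$, where $a$ runs over the real symmetric matrices with eigenvalues in this interval.

We will use two Carleman inequalities. They are of classical type (compare \cite{Car}, \cite{Ho}, \cite{HP}). Since the exact condition on the weight and the uniformity in the coefficients matter to us, we prove them in Appendix \ref{appcarl}. In both, $D$ is an open ball and $\vphi$ is real.

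\begin{lemma}\label{lemcarlI}
Let $\vphi\in C^2(\overline D)$ satisfy $\MM^-(D^2\vphi)>0$ in $\overline D$. There are $\eta_1,\tau_1,C>0$ such that, for $A$ as in Case I with $\eta\leq\eta_1$, for $\tau\geq\tau_1$, and for $f\in W^{1,2}$ compactly supported in $D$,
\begin{equation}\label{eqcarlI}
\|e^{\tau\vphi}f\|\leq C\,\|e^{\tau\vphi}(\partial_2f+A\,\partial_1f)\|.
\end{equation}
\end{lemma}

\begin{lemma}\label{lemcarlII}
Let $\vphi\in C^4(\overline D)$ satisfy $D^2\vphi\geq-bI$ and $D^2\vphi(\nabla\vphi,\nabla\vphi)>b\,|\nabla\vphi|^2$ in $\overline D$, for some constant $b>0$. There are $\kappa_1,\tau_1,C>0$ such that, if $\|a-I\|_\infty+\Lip(a)\leq\kappa_1$, $\tau\geq\tau_1$, and $f\in W^{2,2}$ is compactly supported in $D$, then
\begin{equation}\label{eqcarlII}
\|e^{\tau\vphi}f\|+\|e^{\tau\vphi}\nabla f\|\leq C\,\|e^{\tau\vphi}\tr(aD^2f)\|.
\end{equation}
\end{lemma}

Consider now $u_i\in\Sol(\eta_i)$ and numbers $\tau_i$ such that
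\begin{equation}\label{eqseq}
\eta_i\to0,\qquad\tau_i\to\infty,\qquad\sup_{5Q_0}|u_i|\leq1,\qquad\sup_{Q_0}|u_i|\geq e^{-\tau_i},
\end{equation}
and let $W_i=\tau_i^{-1}\log(1/|u_i|)$. By \cite[Theorem 8.5]{DM}, a subsequence $\Gamma$-converges in $G$ to a lower semicontinuous function $W:G\to[0,\infty]$. This means that $\liminf W_i(x_i)\geq W(x)$ whenever $x_i\to x$, and that $W_i(x_i)\to W(x)$ for some sequence $x_i\to x$. We call any such $W$ a \emph{profile}. For $E\subset G$ compact and $\vphi$ continuous, the definition gives
\begin{equation}\label{eqgamma}
\liminf_{i\to\infty}\,\min_E(W_i-\vphi)\geq\min_E(W-\vphi).
\end{equation}
In particular, $\min_{Q_0}W\leq1$.

\begin{lemma}\label{lemmin}
Let $W$ be the profile of a sequence as in \eqref{eqseq}, let $D$ be a ball centered at $x_0$ with $\overline D\subset G$, and let $\vphi\in C^2(\overline D)$. Suppose that, for large $i$, the inequality \eqref{eqcarlI} (in Case I) or \eqref{eqcarlII} (in Case II) holds for the coefficients of the system of $u_i$, with $\tau=\tau_i$ and $C$ independent of $i$. Then $W-\vphi$ does not have a finite strict minimum over $\overline D$ at $x_0$.
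\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\frac34D)$ equal to $1$ on $\frac12D$, and apply the Carleman inequality to $\chi u_i$ (to each component, in Case II). The lower order terms carry the factor $\eta_i$, so they are absorbed for large $i$. We get
\begin{equation}\label{eqcut}
\|e^{\tau_i\vphi}u_i\|_{L^2(\frac12D)}\lesssim\big\|e^{\tau_i\vphi}(|u_i|+|\nabla u_i|)\big\|_{L^2(\frac34D\setminus\frac12D)}.
\end{equation}
Suppose that the conclusion fails. Adding a constant to $\vphi$, we may assume that $W(x_0)=\vphi(x_0)$. By lower semicontinuity and \eqref{eqgamma}, there is $c>0$ such that $e^{\tau_i\vphi}|u_i|\leq e^{-3c\tau_i}$ in $\overline D\setminus\frac14D$ for large $i$. Fix $\rho$ smaller than one eighth of the radius of $D$, and such that $\vphi$ oscillates by at most $c$ on balls of radius $2\rho$. Covering $\frac34D\setminus\frac12D$ by finitely many balls of radius $\rho$ centered in this set and using \eqref{eqint}, we bound the right hand side of \eqref{eqcut} by $Ce^{-2c\tau_i}$.

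Now take $x_i\to x_0$ with $W_i(x_i)\to W(x_0)$. By \eqref{eqint} again, the left hand side is at least
$$C^{-1}e^{\tau_i(\vphi(x_0)-c)}|u_i(x_i)|=e^{-(c+o(1))\tau_i}.$$
This is a contradiction.
\end{proof}

The goal of this section is to show that a fixed positive power of every profile is integrable. In Case I we use the weak Harnack inequality of Krylov and Safonov, in the form given in \cite[Theorem 4.8(1)]{CC}. A lower semicontinuous function $V$ is called a \emph{supersolution} if $\MM^-(D^2\vphi(x))\leq0$ whenever $\vphi\in C^2$ and $V-\vphi$ has a finite local minimum at $x$.

\begin{theorem}\label{teoKS}
There are $\ve\in(0,1]$ and $C$, depending only on $\Lambda$, such that every continuous real valued supersolution $V\geq0$ in the interior of $4Q_0$ satisfies
$$\Big(\int_{Q_0}V^\ve\,dx\Big)^{1/\ve}\leq C\inf_{2Q_0}V.$$
\end{theorem}

\begin{lemma}\label{lemI}
In Case I, every profile satisfies $\int_{Q_0}W^\ve\,dx<\infty$, with $\ve$ as in Theorem \ref{teoKS}.
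\end{lemma}

\begin{proof}
Suppose that $W-\vphi$ has a finite local minimum at $x_0$ and $\MM^-(D^2\vphi(x_0))>0$. Subtracting from $\vphi$ a small multiple of $|x-x_0|^2$, we make the minimum strict and keep $\MM^-(D^2\vphi)>0$ in a small closed ball around $x_0$. This contradicts Lemmas \ref{lemcarlI} and \ref{lemmin}. So $W$ is a supersolution in $G$, and hence so is $\min(W,T)$ for each $T>0$. Let
$$V_{T,h}(x)=\inf_{y\in G}\big(\min(W(y),T)+h^{-1}|x-y|^2\big).$$
If $x\in4Q_0$ and $Th<1/4$, the infimum is attained at some $y\in G$, and a test function touching $V_{T,h}$ from below at $x$ translates into one for $\min(W,T)$ at $y$. Thus $V_{T,h}$ is a continuous supersolution in the interior of $4Q_0$, and $0\le V_{T,h}\leq W$. As $\min_{Q_0}W\le1$, Theorem \ref{teoKS} gives $\int_{Q_0}V_{T,h}^\ve\,dx\leq C$. We let $h\downarrow0$ and then $T\uparrow\infty$, and conclude by monotone convergence.
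\end{proof}

In Case II the profiles can only be tested with a smaller family of functions. The weak Harnack inequality is then replaced by an argument which follows closely the Key Lemma of \cite{To}.

\begin{lemma}\label{lemII}
In Case II, if $\kappa=\kappa(n)$ is small enough, every profile satisfies $\int_{Q_0}W\,dx<\infty$.
\end{lemma}

\begin{proof}
We first fix some constants depending only on $n$. Let $\delta_0=|B(0,\frac1{2560})|$ and $L=40\sqrt n/\delta_0$. Take an integer $J\geq256L$, and then $\beta>0$ with $(2J)^{2\beta}\leq1+\delta_0/8$.

The Hessian of $|x|^{-\beta}$ at $e_n$ has the eigenvalue $\beta+\beta^2$ in the direction of the gradient, and $-\beta$ in the orthogonal directions. So, for $\gamma_0>0$ small, $\vphi_0(x)=|x|^{-\beta}-\gamma_0|x-e_n|^2$ satisfies the assumptions of Lemma \ref{lemcarlII} in $B(e_n,\gamma_0)$, with $b=\beta+\beta^2/2$. We let $\kappa=\frac12\min(1,\kappa_1)$, where $\kappa_1$ corresponds to this weight. Then
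\begin{equation}\label{eqnomin}
\text{for $t>0$, $\;W-t\,|\cdot-x|^{-\beta}$ has no finite local minimum in $G\setminus\{x\}$.}
\end{equation}
Indeed, a similarity takes $x$ to $0$ and the minimum point to $e_n$. It preserves the conditions $|a^j-I|\le\kappa$ and $\eta_i\to0$. So Lemma \ref{lemmin} applies to a positive multiple of $\vphi_0$, in a small ball centered at $e_n$.

Write $\mu(x,r)=\min_{\overline B(x,r)}W$. Let $0<r_1<r_2<r_3$ with $\overline B(x,r_3)\subset G$, put $\mu_k=\mu(x,r_k)$, and suppose that $\mu_2<\infty$. We show that
\begin{equation}\label{eqthree}
\frac{\mu_1-\mu_2}{r_1^{-\beta}-r_2^{-\beta}}\leq\frac{\mu_2-\mu_3}{r_2^{-\beta}-r_3^{-\beta}}.
\end{equation}
We may assume that $\mu_1>\mu_2$. Let $t$ be larger than the right hand side. The minimum of $W(y)-t|y-x|^{-\beta}$ over $r_1\leq|y-x|\leq r_3$ is at most $\mu_2-tr_2^{-\beta}$, which is less than $\mu_3-tr_3^{-\beta}$. So it is not attained on the outer sphere, and by \eqref{eqnomin} it is attained on the inner one. Thus $\mu_1-tr_1^{-\beta}\leq\mu_2-tr_2^{-\beta}$, and \eqref{eqthree} follows.

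In particular, $\mu_1=\infty$ forces $\mu_2=\infty$. So the interior of $\{W=\infty\}$ is closed in $G$. Since $\min_{Q_0}W\le1$, it is empty, and $\mu$ is always finite. In terms of the slopes
$$\sigma_x(r_1,r_2)=\frac{\mu(x,r_1)-\mu(x,r_2)}{\log(r_2/r_1)},$$
the inequality \eqref{eqthree} implies
\begin{equation}\label{eqslope}
\sigma_x(r_1,r_2)\leq(r_3/r_1)^\beta\,\sigma_x(r_2,r_3).
\end{equation}

Let $\nu(x,r)=\mu(x,r)-\mu(x,2r)$. Suppose that $\overline B(x,2r)\subset G$, that $|x-y|\leq\gamma r$ with $0<\gamma\leq\frac1{10}$, and that $0<s\leq r/2$. By the inclusions between the balls involved,
$$\sigma_y\big((1+\gamma)r,(2-\gamma)r\big)\leq\frac{\nu(x,r)}{\log\frac{2-\gamma}{1+\gamma}}\leq\frac{(1+5\gamma)\,\nu(x,r)}{\log2}.$$
We apply \eqref{eqslope} twice, with the radii $s$, $2s$, $(1+\gamma)r$, $(2-\gamma)r$, and obtain
\begin{equation}\label{eqshift}
\nu(y,s)\leq(1+5\gamma)\,(2r/s)^{2\beta}\,\nu(x,r).
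\end{equation}
Applying it once, without the radius $2s$, we also get
\begin{equation}\label{eqincr}
\mu(y,s)-\mu(x,r)\leq\mu(y,s)-\mu(y,(1+\gamma)r)\leq C(r/s)\,\nu(x,r).
\end{equation}
For a cube $Q$ with $\overline B(x_Q,2L\ell(Q))\subset G$, set $\nu(Q)=\nu(x_Q,L\ell(Q))$. Divide $Q$ into $J^n$ equal cubes, which we call its children. They satisfy the same inclusion.

\begin{claim*}
The average of $\nu(P)$ over the children $P$ of $Q$ is at most $(1-\delta_0/6)\,\nu(Q)$.
\end{claim*}

Write $\ell=\ell(Q)$. By \eqref{eqshift} with $\gamma=\sqrt n/L$, every child satisfies
$$\nu(P)\leq(1+\delta_0/8)^2\,\nu(Q)\leq(1+\delta_0/3)\,\nu(Q).$$
By \eqref{eqshift} again, $\nu(x_Q,\ell/8)\leq2\nu(Q)$. Let $\rho=\ell/128$ and split $[\ell/8,\ell/4]$ into eight intervals of length $2\rho$. One of them, say $[r,r+2\rho]$, satisfies $\mu(x_Q,r)-\mu(x_Q,r+2\rho)\leq\nu(Q)/4$. If $z$ minimizes $W$ in $\overline B(x_Q,r)$, it follows that $\nu(z,\rho)\leq\nu(Q)/4$. A child $P$ which meets $B(z,\rho/20)$ has $|x_P-z|\leq\rho/10$ and $L\ell(P)\leq\rho/2$. So \eqref{eqshift} with $\gamma=\frac1{10}$ gives $\nu(P)\leq2\nu(z,\rho)\leq\nu(Q)/2$. These children fill a proportion at least $\delta_0$ of $Q$. As $(1-\delta_0)(1+\delta_0/3)+\delta_0/2\leq1-\delta_0/6$, the claim follows.

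For $x\in Q$, let $Q=P_0\supset P_1\supset\dots$ be successive children containing $x$. By lower semicontinuity, $\mu(x_{P_j},L\ell(P_j))\to W(x)$. So \eqref{eqincr} yields
$$W(x)\leq\mu(x_Q,L\ell(Q))+C\sum_{j\geq0}\nu(P_j).$$
By the claim, the mean of $\nu(P_j)$ over $x\in Q$ is at most $(1-\delta_0/6)^j\nu(Q)$. Hence $W\in L^1(Q)$. Finitely many such cubes cover $Q_0$.
\end{proof}

From now on $\kappa$ is fixed as in this lemma, and we set $\ve=1$ in Case II.

\section{The Key Lemma}

Let $u\in\Sol(\eta)$. For a cube $Q\subset Q_0$ we write $S(Q)=\sup_Q|u|$ and, if $S(Q)>0$, we define the doubling index
$$N(Q)=\log\frac{S(5Q)}{S(Q)}.$$
We say that $Q$ is \emph{terminal} if $\min_Q|u|\geq\frac12S(Q)>0$. We put $\Phi(Q)=0$ if $Q$ is terminal, and $\Phi(Q)=1+N(Q)$ otherwise. Finally, $\DD_k(Q)$ is the partition of $Q$ into cubes of side length $2^{-k}\ell(Q)$.

\begin{keylemma}\label{keylemma}
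There are $\eta_0>0$ and an integer $K$ with the following property. Let $u\in\Sol(\eta_0)$ and let $Q\subset Q_0$ be a cube with $S(Q)>0$. Then there is $k=k(Q)\in\{1,\dots,K\}$ such that $S(P)>0$ for all $P\in\DD_k(Q)$, and
\begin{itemize}
\item[(a)] $\displaystyle\sum_{P\in\DD_k(Q)}|P|\,\Phi(P)^\ve\leq\frac12\,|Q|\,(1+N(Q))^\ve$,
\item[(b)] $\displaystyle\sum_{P\in\DD_k(Q)}|P|\,\Big(\log\frac{S(Q)}{S(P)}\Big)^\ve\leq K\,|Q|\,(1+N(Q))^\ve$.
\end{itemize}
\end{keylemma}

Notice that $k$ may depend on $u$ and $Q$. Because of this freedom, no modulus of continuity for the profiles is needed.

\begin{proof}
By rescaling, it is enough to consider $Q=Q_0$. If the lemma is false, then for each $i\geq1$ there is a counterexample $u_i$ with $\eta_0=1/i$ and $K=i$. We write $S_i,N_i,\Phi_i$ for the quantities associated with $u_i$, normalize $S_i(5Q_0)=1$, and set $\tau_i=1+N_i(Q_0)$. Then $S_i(Q_0)\geq e^{-\tau_i}$. We will find a subsequence and a fixed $k$ such that $S_i(P)>0$ for all $P\in\DD_k(Q_0)$ and large $i$, and
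\begin{equation}\label{eqgoal}
\limsup_{i\to\infty}\sum_{P\in\DD_k(Q_0)}\!|P|\Big(\frac{\Phi_i(P)}{\tau_i}\Big)^\ve<\frac12,\qquad
\limsup_{i\to\infty}\sum_{P\in\DD_k(Q_0)}\!|P|\Big(\frac{-\log S_i(P)}{\tau_i}\Big)^\ve<\infty.
\end{equation}
For large $i$ this contradicts the choice of $u_i$. Below, $P_k(x)$ denotes the cube of $\DD_k(Q_0)$ which contains $x$ in its interior. It is defined for all $k$ and almost all $x\in Q_0$. Observe that $5P_k(x)\subset G$ when $k\geq1$.

Suppose first that $\tau_i\to\infty$ along a subsequence. Then \eqref{eqseq} holds, and we may assume that $W_i$ $\Gamma$-converges to a profile $W$. By Lemmas \ref{lemI} and \ref{lemII}, $W^\ve\in L^1(Q_0)$. Let $W(x)<\infty$ and $P=P_k(x)$. Since $W_i(x_i)\to W(x)$ for some $x_i\to x$, we have
$$\limsup_{i\to\infty}\frac{-\log S_i(P)}{\tau_i}=\limsup_{i\to\infty}\,\min_PW_i\leq W(x).$$
This gives, for every $k$, the positivity of $S_i(P)$ and the second inequality in \eqref{eqgoal}. Using also \eqref{eqgamma}, we get
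$$\limsup_{i\to\infty}\frac{\Phi_i(P)}{\tau_i}\leq\limsup_{i\to\infty}\Big(\min_PW_i-\min_{5P}W_i\Big)\leq W(x)-\min_{5P_k(x)}W=:\omega_k(x).$$
So the first upper limit in \eqref{eqgoal} is at most $\int_{Q_0}\omega_k^\ve\,dx$. Now $0\leq\omega_k\leq W$, and $\omega_k\to0$ a.e.\ because $W$ is lower semicontinuous and finite a.e. By dominated convergence, the integral is less than $1/2$ for large $k$.

Suppose now that the $\tau_i$ are bounded. By the interior estimates, a subsequence of $u_i$ converges locally uniformly in $G$ to a solution $u$ of an elliptic system with constant coefficients. Thus $u$ is real analytic and $|u|\leq1$. It is not identically zero, because $S_i(Q_0)\geq e^{-\tau_i}$. Hence $W:=\log(1/|u|)$ is locally integrable in $G$, by the Weierstrass preparation theorem applied to $|u|^2$. If $u(x)\neq0$ and $P=P_k(x)$, then
$$\limsup_{i\to\infty}\,(-\log S_i(P))\leq W(x),\qquad\limsup_{i\to\infty}\Phi_i(P)\leq1+W(x).$$
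As $\tau_i\ge1$, the positivity of $S_i(P)$ and the second inequality in \eqref{eqgoal} follow again. Let $U_k$ be the union of the cubes $P\in\DD_k(Q_0)$ with $\min_P|u|\leq\frac12\sup_P|u|$. The remaining cubes are terminal for $u_i$ when $i$ is large. So the first upper limit in \eqref{eqgoal} is at most $\int_{U_k}(1+W)^\ve\,dx$. A point where $u\neq0$ belongs to only finitely many $U_k$, and so this integral tends to $0$ as $k\to\infty$.
\end{proof}

\section{The proof of Theorems \ref{teomain} and \ref{teohigh}}

We iterate the Key Lemma to obtain a local version of \eqref{eqmain}. Its part (a) says that $2^j\Phi^\ve$ is a supermartingale along a random chain of cubes. This takes the place of the law of large numbers in \cite{To}.

\begin{lemma}\label{lemlocal}
Let $\delta=1/(2K)$. If $u\in\Sol(\eta_0)$ and $S(Q_0)>0$, then for all $t>0$,
$$\HH^{n-\delta}_\infty\big(\{x\in Q_0:|u(x)|<\tfrac12e^{-t}S(Q_0)\}\big)\lesssim\Big(\frac{1+N(Q_0)}t\Big)^\ve.$$
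\end{lemma}

\begin{proof}
Write $\tau=1+N(Q_0)$. Let $\FF_0=\{Q_0\}$, and let $\FF_{j+1}$ be the union of the families $\DD_{k(Q)}(Q)$ over the non-terminal cubes $Q\in\FF_j$. For a cube $P\in\FF_{j+1}$ which comes from $Q\in\FF_j$, put $g(P)=\log(S(Q)/S(P))$. By the Key Lemma and induction,
\begin{equation}\label{eqiter}
\sum_{Q\in\FF_j}|Q|\,\Phi(Q)^\ve\leq2^{-j}\tau^\ve,\qquad\sum_{P\in\FF_{j+1}}|P|\,g(P)^\ve\leq K\,2^{-j}\tau^\ve.
\end{equation}
Every $P\in\FF_j$ has $\ell(P)\geq2^{-Kj}$, so that $\ell(P)^{n-\delta}\leq2^{j/2}|P|$.

A non-terminal cube has $\Phi\geq1$. By \eqref{eqiter}, the union of the non-terminal cubes of $\FF_j$ has content at most $C2^{-j/2}\tau^\ve$. So, outside a set of zero content, each $x\in Q_0$ belongs to a finite chain $Q_0=P_0\supset\dots\supset P_h$, with $P_j\in\FF_j$ and $P_h$ terminal. For such a point,
$$|u(x)|\geq\tfrac12S(P_h)=\tfrac12S(Q_0)\exp\Big(-\sum_{j=1}^hg(P_j)\Big).$$
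Let $t_j=c\,2^{-j/(4\ve)}\,t$, with $c$ chosen so that $\sum_{j\geq1}t_j=t$. If $|u(x)|<\frac12e^{-t}S(Q_0)$, then $g(P_j)>t_j$ for some $j$. Hence, by \eqref{eqiter}, the content in the statement is bounded by a constant times
$$\sum_{j\geq1}2^{j/2}\sum_{P\in\FF_j:\,g(P)>t_j}|P|\lesssim\sum_{j\geq1}2^{-j/2}\,\frac{\tau^\ve}{t_j^\ve}\lesssim\frac{\tau^\ve}{t^\ve}\sum_{j\geq1}2^{-j/4},$$
and the last series converges.
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{teomain} and \ref{teohigh}]
In the setting of Theorem \ref{teomain}, let $R$ be as in \eqref{eqblock} near a given point. There the function $\tilde u=R^{-1}u$ satisfies $|\tilde u|\approx|u|$ and solves \eqref{eqsys} with the matrix $R^{-1}AR$ and a larger constant $M$. In the setting of Theorem \ref{teohigh}, we let $\tilde u=u$. Rescaling a small cube to unit size does not change $\Lambda$ or $\kappa$, and it makes the Lipschitz constants and the lower order terms small. Hence every point of $\Omega$ is the center of a cube $Q$, independent of $u$, such that $5Q\subset\Omega$ and $\tilde u(x_Q+\ell(Q)\,\cdot)\in\Sol(\eta_0)$.

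Choose finitely many of these cubes whose interiors cover $F$ and have a connected union. Lemma \ref{lemlocal} remains true if $\ve$ and $\delta$ are decreased, so we may use the same exponents for all of them.

Suppose that one of the cubes satisfies $\sup_Q|u|\geq e^{-C_1N}$. As $|u|\leq1$, the doubling index of $\tilde u$ on $Q$ is at most $CN$. Then
\begin{equation}\label{eqcube}
\HH^{n-\delta}_\infty\big(\{x\in Q:|u(x)|\leq e^{-t}\}\big)\leq C_2\,(N/t)^\ve\quad\text{for all $t>0$.}
\end{equation}
Indeed, when $t/N$ is large this follows from Lemma \ref{lemlocal} with $t/2$ in place of $t$, and otherwise it is trivial. Let $Q'$ be another of the cubes, whose interior meets that of $Q$. If $t=C_3N$ with $C_3$ large, the set in \eqref{eqcube} cannot contain $Q\cap Q'$. So $\sup_{Q'}|u|\geq e^{-C_3N}$.

At least one cube satisfies $\sup_Q|u|\geq e^{-N}$. By connectedness, \eqref{eqcube} holds for all the cubes, and summing over them gives \eqref{eqmain}.

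Finally, let $u$ be any non-zero solution. We apply \eqref{eqmain} to a multiple of $u$, in a relatively compact subdomain, with an arbitrary compact set $F$ on which $u\not\equiv0$. Letting $t\to\infty$, we see that $\{x\in F:u(x)=0\}$ has zero $(n-\delta)$-dimensional content, and therefore zero measure.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{coroscalar}]
By ellipticity we may assume that the symbol $p(z)=p(x;1,z)$ and its local factors $p_1,p_2$ are monic in $z$. The vector $U=(\partial_1^{d-1-j}\partial_2^jw)_{0\le j<d}$ satisfies $|\partial_2U-T\partial_1U|=|Pw|$, where $T$ is the companion matrix of $p$. The transpose of $T$ represents multiplication by $z$ on $\C[z]/(p)$ in the monomial basis. Consider instead the basis
$$z^jp_2\quad(0\le j<\deg p_1),\qquad z^j\quad(0\le j<\deg p_2),$$
which is Lipschitz in $x$. In this basis the multiplication is block triangular, and the diagonal blocks have characteristic polynomials $p_1$ and $p_2$. Their eigenvalues are simple, so locally they can be diagonalized by Lipschitz matrices. Transposing and reordering the blocks, we see that $-T$ is admissible.

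Each derivative $g=\partial^\alpha w$ with $s\leq|\alpha|\leq d-2$ satisfies $|\partial_2g+i\partial_1g|\leq2|\nabla g|$. Adjoining these components to one of the diagonal blocks, we find that $u=(\partial^\alpha w)_{s\leq|\alpha|<d}$ solves an admissible system \eqref{eqsys} in a domain $\Omega'$ with $F\subset\Omega'\Subset\Omega$. Subtracting from $w$ a polynomial of degree less than $s$ changes neither $u$ nor the inequality for $w$. So the interior $W^{d,4}$ estimates and the bound $|D^sw|\le1$ show that $\|u\|_{C^{1/2}(\Omega')}\lesssim1$.

It remains to pass from the sublevel sets of $u$ to those of $D^sw$. If $\|g\|_{C^{1,1/2}}\lesssim1$ on a square and $0<h<1$, then in that square
\begin{equation}\label{eqsub}
\big|\{|g|\leq h^4,\ |\partial_jg|\geq h\}\big|\lesssim h.
\end{equation}
To see this, split each segment parallel to $e_j$ into $O(h^{-2})$ intervals of length at most $ch^2$. On an interval which contains a point with $|\partial_jg|\geq h$, some function $\re(e^{i\theta}g)$ has derivative at least $h/2$. So the set meets this interval in length at most $4h^3$, and \eqref{eqsub} follows from Fubini's theorem.

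Put $h_k=\exp(-4^{s-k}t)$ for $s\leq k<d$, and suppose that $|D^sw(x)|\leq e^{-t}$. Either all the derivatives of each order $k\in[s,d-1]$ are at most $h_k$ at $x$, so that $|u(x)|\lesssim h_{d-1}$, or $x$ belongs to one of the sets in \eqref{eqsub}, with $g$ a derivative of some order $k\le d-2$ and $h=h_{k+1}$. By Theorem \ref{teomain} and \eqref{eqsub}, these points of $F$ have measure at most $C(N/t)^\ve+Ce^{-ct}\lesssim(N/t)^\ve$.
\end{proof}

\appendix

\section{The Carleman inequalities}\label{appcarl}

By density we may take $f$ smooth. Let $v=e^{\tau\vphi}f$, and set
$$X_j=\partial_j-\tau\,\partial_j\vphi,\qquad Y_j=\partial_j+\tau\,\partial_j\vphi.$$
Then $X_jv=e^{\tau\vphi}\partial_jf$, $X_j^*=-Y_j$, and $[X_j,Y_k]=2\tau\vphi_{jk}$. For a Lipschitz scalar or matrix function $g$ and compactly supported $v,w$ of class $C^2$, integration by parts gives
\begin{multline}\label{eqXY}
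\langle gX_jv,X_kw\rangle-\langle gY_kv,Y_jw\rangle\\
=2\tau\langle\vphi_{jk}\,gv,w\rangle-\langle(\partial_kg)X_jv,w\rangle+\langle(\partial_jg)Y_kv,w\rangle.
\end{multline}
The constants below may depend on $\vphi$, $D$ and $\Lambda$.

\begin{proof}[Proof of Lemma \ref{lemcarlI}]
Suppose first that $A$ is normal. Write $T_1=A$, $T_2=I$, $P=\sum T_jX_j$ and $\widetilde P=\sum T_j^*Y_j$. By normality, $g_{jk}:=T_k^*T_j=T_jT_k^*$. Summing \eqref{eqXY} with $g=g_{jk}$ and $w=v$, we obtain
$$\|Pv\|^2-\|\widetilde Pv\|^2\geq2\tau\Big\langle\sum_{j,k}\vphi_{jk}\,g_{jk}v,v\Big\rangle-C\eta\,\big(\|\nabla v\|+\tau\|v\|\big)\|v\|.$$
The matrix $\sum\vphi_{jk}g_{jk}$ is Hermitian, and its eigenvalues are the numbers $\tr(a_\lambda D^2\vphi)$, with $\lambda$ an eigenvalue of $A$. They are at least $c=\min_{\overline D}\MM^-(D^2\vphi)>0$. Also, freezing $A$ at the center of $D$ and using Plancherel's theorem, we get for small $\eta$
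$$\|\nabla v\|\lesssim\|\partial_2v+A\partial_1v\|\lesssim\|Pv\|+\tau\|v\|.$$
Thus $\|Pv\|^2\geq2c\tau\|v\|^2-C\eta(\|Pv\|+\tau\|v\|)\|v\|$. For $\eta$ small and $\tau\geq1$, the last two estimates yield
\begin{equation}\label{eqnormal}
\tau^{1/2}\|e^{\tau\vphi}f\|+\tau^{-1/2}\|e^{\tau\vphi}\nabla f\|\lesssim\|e^{\tau\vphi}(\partial_2f+A\partial_1f)\|.
\end{equation}

In general, split $f=(f',f'')$ according to the blocks, and let $E$ be the norm on the right hand side of \eqref{eqcarlI}. By \eqref{eqnormal} for $A''$, we have $\|e^{\tau\vphi}f''\|\lesssim\tau^{-1/2}E$ and $\|e^{\tau\vphi}\nabla f''\|\lesssim\tau^{1/2}E$. By \eqref{eqnormal} for $A'$, we then have $\|e^{\tau\vphi}f'\|\lesssim\tau^{-1/2}(E+\|e^{\tau\vphi}B\partial_1f''\|)\lesssim E$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemcarlII}]
Let $P_a=\sum a_{jk}X_jX_k$, $\widetilde P_a=\sum\bar a_{jk}Y_jY_k$, and
$$\CC_a=\|P_av\|^2-\|\widetilde P_av\|^2,\qquad E^2=\tau^3\|v\|^2+\tau\|\nabla v\|^2+\tau^{-1}\|D^2v\|^2.$$
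A product of $r\leq2$ of the operators $X_j,Y_j$, applied to $v$, has norm at most $C\tau^{r-3/2}E$. Use \eqref{eqXY}, then the commutation relation, and then \eqref{eqXY} again, to pass successively between the four quantities
$$\langle gX_jX_kv,X_lX_pv\rangle,\quad\langle gY_lX_kv,Y_jX_pv\rangle,\quad\langle gX_kY_lv,X_pY_jv\rangle,\quad\langle gY_pY_lv,Y_kY_jv\rangle.$$
At each step the error is at most $C(\|g\|_\infty+\Lip(g))E^2$. Now $\CC_a$ is the sum over $j,k,l,p$ of the first quantity minus the last one, with $g=a_{jk}\bar a_{lp}$. By linearity in $g$, for $\kappa_1\le1$ we get the first two of the following estimates, and the third one is immediate:
\begin{equation}\label{eqpert}
|\CC_I|\lesssim E^2,\qquad|\CC_a-\CC_I|\lesssim\kappa_1E^2,\qquad\tau^{-1}\|(P_a-P_I)v\|^2\lesssim\kappa_1^2E^2.
\end{equation}

Write $P_I=P_++P_-$ and $\widetilde P_I=P_+-P_-$, where $P_+=\Delta+\tau^2|\nabla\vphi|^2$ and $P_-=-\tau(2\nabla\vphi\cdot\nabla+\Delta\vphi)$. Integration by parts gives
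\begin{align*}
\tfrac12\CC_I&=2\re\langle P_+v,P_-v\rangle\\
&=\int\Big(4\tau D^2\vphi(\nabla v,\nabla\bar v)+4\tau^3D^2\vphi(\nabla\vphi,\nabla\vphi)|v|^2-\tau\,\Delta^2\vphi\,|v|^2\Big)dx.
\end{align*}
Since $\|\nabla v\|^2=\tau^2\|v\nabla\vphi\|^2-\langle P_+v,v\rangle$, the assumptions on $\vphi$ imply that, for large $\tau$,
$$\CC_I\geq c\,\tau^3\|v\|^2-C\tau\|P_+v\|\,\|v\|.$$
Moreover $E^2\lesssim\tau^3\|v\|^2+\tau^{-1}\|P_+v\|^2$, because $\|D^2v\|\approx\|\Delta v\|$. Hence $cE^2\leq\CC_I+C\tau^{-1}\|P_+v\|^2$. By the parallelogram law, $\|P_+v\|^2\leq\|P_Iv\|^2-\frac12\CC_I$. So \eqref{eqpert} gives, for $\tau$ large and $\kappa_1$ small,
$$\tfrac c2E^2\leq\CC_a+C\tau^{-1}\|P_av\|^2\leq2\,\|P_av\|^2.$$
This implies \eqref{eqcarlII}.
\end{proof}

\section{A solution with a large zero set}\label{appex}

Here we prove Theorem \ref{teoex}. The proof of Lemma \ref{lemI} suggests that the Hessian of $\log|u|$ must have a positive eigenvalue, in an approximate sense. We construct a function $f$ with this property which tends to $-\infty$ on a Cantor set, and then a solution with $\log|u|$ close to $f$. As in the classical counterexamples \cite{Pl}, \cite{Al}, local solutions are cut off where they are dominated by their neighbors.

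\begin{lemma}\label{lemf}
Let $D$ be the unit disc and let $\delta>0$. There are a self-similar Cantor set $Z\subset D$ with $\dim_HZ>2-\delta$, a number $\beta>1/\delta$, and $f\in C^\infty(D\setminus Z)$ such that, with $r=\dist(\cdot,Z)$,
$$-f\approx r^{-\beta},\qquad|D^jf|\lesssim r^{-\beta-j}\quad(j=1,2,3),\qquad\lambda_{\max}(D^2f)\gtrsim r^{-\beta-2}.$$
\end{lemma}

\begin{proof}
For small $\rho$, take $J\gtrsim\rho^{-2}$ maps $T_kx=c_k+\rho x$ such that the discs $T_k\overline D$ are disjoint and contained in $D$. Their attractor $Z$ has dimension $\log J/\log(1/\rho)$, which exceeds $2-\delta$ if $\rho$ is small. Let $U=\overline D\setminus\bigcup_kT_kD$, and take $r_0>0$ so small that the closed collars of width $r_0$ along the boundary circles of $U$ are disjoint.

Let $H$ solve $\Delta H=1$ in $U$, with $H=0$ on $\partial D$ and $H=-L_1$ on the inner circles. If $L_1$ is large, the strong maximum principle gives $H>-L_1+1$ on the circles $|x-c_k|=\rho+r_0$. In the $k$-th inner collar consider the function $-L_1+|x-c_k|^2$, and in the outer collar the function $1+L_2(|x|^2-1)$, with $L_2$ large. Each of them is larger than $H$ on the boundary circle and smaller than $H$ on the other edge of the collar. In each collar, replace $H$ by a regularized maximum of $H$ and this function, and then subtract a constant on all of $U$. We obtain a smooth function $H_1<-1$ on $U$ with $\Delta H_1>0$. Near each boundary circle, it is radial with respect to the center of that circle and has positive radial derivative.

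The Hessian of any radial function with positive radial derivative has a positive eigenvalue, in the tangential direction. Choose $\beta>1/\delta$ with $\rho^{-\beta}>\max_U|H_1|$. Modify $H_1$ in thin collars, keeping it radial with positive radial derivative, so that the new function $f$ equals $|x|-2$ near $\partial D$ and $\rho^{-\beta}(|T_k^{-1}x|-2)$ near $\partial T_kD$. Then $f\le-1$ and $\lambda_{\max}(D^2f)\geq c>0$ on $U$. The rule $f\circ T_k=\rho^{-\beta}f$ extends $f$ smoothly to $D\setminus Z$. Since $r\approx\rho^j$ on the copies of $U$ of generation $j$, the estimates follow by scaling.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teoex}]
Let $f$ and $r$ be as in Lemma \ref{lemf}. The matrices $r^{\beta+2}D^2f$ lie in a compact set of symmetric matrices, each of which has a positive eigenvalue. Every positive definite $2\times2$ matrix is a multiple of some $a_\lambda$. So there are finitely many closed discs in $\C\setminus\R$ such that, for each $y\in D\setminus Z$, all the points $\lambda$ of one of these discs satisfy
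$$\tr(a_\lambda D^2f(y))\approx r(y)^{-\beta-2}.$$
We assign such a disc to $y$.

For $\lambda$ in this disc, let $\zeta=(x_1-y_1)-\lambda(x_2-y_2)$, so that $(\partial_2+\lambda\partial_1)\zeta=0$. The second order Taylor polynomial of $f$ at $y$ can be written as $\re q(\zeta)+b|\zeta|^2$, where $q$ is a complex quadratic polynomial and $b=\tr(a_\lambda D^2f(y))/|\lambda-\bar\lambda|^2$. Put $g_y=e^{q(\zeta)}$, which satisfies $(\partial_2+\lambda\partial_1)g_y=0$, and let
$$h=r^{1+\beta/3},\qquad\Theta=r^{-\beta-2}h^2=r^{-\beta/3}.$$
There are constants $0<c_1\leq C_1$, independent of $y$ and $\lambda$, such that
$$c_1\Theta(y)\,\frac{|x-y|^2}{h(y)^2}\leq b|\zeta|^2\leq C_1\Theta(y)\,\frac{|x-y|^2}{h(y)^2}.$$
Fix $L\geq3$ with $c_1L^2\geq10C_1$. As $r^{-\beta-3}h^3=1$, Taylor's formula gives, for small $r(y)$,
\begin{equation}\label{eqgauss}
\log|g_y(x)|=f(x)-b|\zeta|^2+O(1)\quad\text{if $|x-y|\leq2Lh(y)$.}
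\end{equation}
Notice also that, if $|x-y|\leq2L(h(x)+h(y))$ and both points are close to $Z$, then $r(x)/r(y)$ is close to $1$.

Let $r_1$ be small, and take a maximal family of disjoint discs $B(y,h(y))$ with $0<r(y)<r_1$. The discs $B(y,3h(y))$ cover $\{0<r<r_1\}$, and each disc $B(y,2Lh(y))$ meets a bounded number of the others. So the centers can be split into finitely many classes $I_1,\dots,I_m$ such that, within each class, the discs $B(y,2Lh(y))$ are disjoint and the assigned disc in $\C\setminus\R$ is the same. Choose distinct numbers $\lambda_1,\dots,\lambda_m$ in the respective assigned discs, and use $\lambda_j$ to define $g_y$ for $y\in I_j$. Let $\chi_y$ be a standard cut-off function which equals $1$ on $B(y,Lh(y))$ and is supported in $B(y,2Lh(y))$. We define
$$u^j=\sum_{y\in I_j}\chi_y\,g_y,\qquad A={\rm diag}(\lambda_1,\dots,\lambda_m).$$
At each point, at most one term of each sum is non-zero. So \eqref{eqgauss} shows that, as $r\to0$,
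$$f-(9C_1+o(1))\,\Theta\leq\log|u|\leq f+O(1).$$
Only the derivatives of the cut-off functions contribute to $\partial_2u+A\partial_1u$, and they vanish on $B(y,Lh(y))$. Therefore
$$|\partial_2u+A\partial_1u|\lesssim h^{-1}\exp\big(f-(10C_1-o(1))\,\Theta\big)=o(|u|).$$
Every derivative of $u$ is bounded by $e^f$ times a negative power of $r$, so $u$ extends smoothly by zero to $Z$. Since $\Theta=o(|f|)$, we have $\log(1/|u|)\approx r^{-\beta}$ near $Z$.

Finally, let $\Omega=T_1^jD$ with $j$ large. Then $u$ solves \eqref{eqsys} in $\Omega$ with $M=1$. Its zero set there is $T_1^jZ$, which is similar to $Z$, and $r\approx\dist(\cdot,T_1^jZ)$ in $\Omega$.
\end{proof}

\begin{thebibliography}{LMNN}

\bibitem[Al]{Al} S. Alinhac. {\em Non-unicit\'e pour des op\'erateurs diff\'erentiels \`a caract\'eristiques complexes simples.} Ann. Sci. \'Ecole Norm. Sup. (4) 13 (1980), 385--393.

\bibitem[Az]{Az} V. Azarin. {\em Growth theory of subharmonic functions.} Birkh\"auser, Basel, 2009.

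\bibitem[CC]{CC} L. Caffarelli and X. Cabr\'e. {\em Fully nonlinear elliptic equations.} Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem[Cal]{Cal} A.P. Calder\'on. {\em Uniqueness in the Cauchy problem for partial differential equations.} Amer. J. Math. 80 (1958), 16--36.

\bibitem[Car]{Car} T. Carleman. {\em Sur un probl\`eme d'unicit\'e pour les syst\`emes d'\'equations aux d\'eriv\'ees partielles \`a deux variables ind\'ependantes.} Ark. Mat. Astr. Fys. 26B (1939), no. 17, 1--9.

\bibitem[DM]{DM} G. Dal Maso. {\em An introduction to $\Gamma$-convergence.} Birkh\"auser, Boston, 1993.

\bibitem[DLM]{DLM} M. Di Cristo, C.-L. Lin, A. Morassi, E. Rosset, S. Vessella, and J.-N. Wang. {\em Doubling inequalities for anisotropic plate equations and applications to size estimates of inclusions.} Inverse Problems 29 (2013), 125012.

\bibitem[Do]{Do} A. Douglis. {\em On uniqueness in Cauchy problems for elliptic systems of equations.} Comm. Pure Appl. Math. 13 (1960), 593--607.

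\bibitem[FG]{FG} D.G. de Figueiredo and J.-P. Gossez. {\em Strict monotonicity of eigenvalues and unique continuation.} Comm. Partial Differential Equations 17 (1992), 339--346.

\bibitem[Ga]{Ga} J.M. Gallegos. {\em Size of the zero set of solutions of elliptic PDEs near the boundary of Lipschitz domains with small Lipschitz constant.} Calc. Var. Partial Differential Equations 62 (2023).

\bibitem[HP]{HP} G.N. Hile and M.H. Protter. {\em Unique continuation and the Cauchy problem for first order systems of partial differential equations.} Comm. Partial Differential Equations 1 (1976), 437--465.

\bibitem[Ho]{Ho} L. H\"ormander. {\em On the uniqueness of the Cauchy problem, I and II.} Math. Scand. 6 (1958), 213--225, and 7 (1959), 177--190.

\bibitem[Lo]{Lo} A. Logunov. {\em Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure.} Ann. of Math. (2) 187 (2018), 221--239.

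\bibitem[LM1]{LM1} A. Logunov and E. Malinnikova. {\em Nodal sets of Laplace eigenfunctions: estimates of the Hausdorff measure in dimensions two and three.} Oper. Theory Adv. Appl. 261 (2018), 333--344.

\bibitem[LM2]{LM2} A. Logunov and E. Malinnikova. {\em Quantitative propagation of smallness for solutions of elliptic equations.} Proceedings of the International Congress of Mathematicians (Rio de Janeiro, 2018), Vol. III.

\bibitem[LMNN]{LMNN} A. Logunov, E. Malinnikova, N. Nadirashvili, and F. Nazarov. {\em The sharp upper bound for the area of the nodal sets of Dirichlet Laplace eigenfunctions.} Geom. Funct. Anal. 31 (2021), 1219--1244.

\bibitem[MRV1]{MRV1} A. Morassi, E. Rosset, and S. Vessella. {\em Sharp three sphere inequality for perturbations of a product of two second order elliptic operators and stability for the Cauchy problem for the anisotropic plate equation.} J. Funct. Anal. 261 (2011), 1494--1541.

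\bibitem[MRV2]{MRV2} A. Morassi, E. Rosset, and S. Vessella. {\em Estimating area of inclusions in anisotropic plates from boundary data.} Discrete Contin. Dyn. Syst. Ser. S 6 (2013), 501--515.

\bibitem[Pl]{Pl} A. Pli\'s. {\em A smooth linear elliptic differential equation without any solution in a sphere.} Comm. Pure Appl. Math. 14 (1961), 599--617.

\bibitem[Re]{Re} R. Regbaoui. {\em Unique continuation from sets of positive measure.} In: Carleman estimates and applications to uniqueness and control theory, Progr. Nonlinear Differential Equations Appl. 46, Birkh\"auser, 2001, 179--190.

\bibitem[To]{To} X. Tolsa. {\em Unique continuation at the boundary for harmonic functions in $C^1$ domains and Lipschitz domains with small constant.} Comm. Pure Appl. Math. 76 (2023), 305--336.

\end{thebibliography}
\end{document}
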